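# Quantization and Singular Reduction beyond Complete Intersections

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that quantization commutes with reduction, in every degree of the Koszul complex, for singular momentum maps whose components need not form a regular sequence. The hypothesis is an inequality between isotropy weights and roots. For compact groups acting on cotangent bundles the answer is complete: quantization commutes with reduction in this sense if and only if the principal isotropy algebra is abelian. The proof realizes the quantum Koszul complex inside a mixed Hodge module. As an application, all Koszul homology modules of the commutator equations of a reductive Lie algebra are Cohen–Macaulay.

## 1 Introduction

Deformation quantization [BFFLS] describes quantum observables by a star product on the functions of a phase space. If first class constraints are present, one wants to impose them after quantization and obtain a deformation of the reduced observables. For smooth reductions of symplectic manifolds this is well understood [Fed2, BHW, Bor]. Dippell, Esposito and Schnitzer [DES] recently settled the case of homogeneous star products with smooth linear constraints.

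The constraints coming from a symmetry are the components of a momentum map $J$, and $J^{-1}(0)$ is usually singular. This raises two questions:

- Is the classical limit of the left ideal generated by the quantum constraints equal to the ideal $(J)$, so that the reduced algebra is a deformation?
- Does the same hold for the relations among the constraints, i.e. for the whole Koszul homology?

Bordemann, Herbig and Pflaum [BHP] give a positive answer when the Koszul complex of $J$ is acyclic. This complete intersection hypothesis is analysed in [HS], and it is also the usual assumption in algebraic quantum Hamiltonian reduction, see e.g. [Kuw]. Without it the quantum constraints can be inconsistent, as happens for $\mathrm U(2)$ acting on $\mathbb C^2$. The main case studied beyond it is the adjoint representation [LS, Gin]. There the first question is answered by the recent theorem of Sempliner and Yang [SY] on the commuting scheme. We know of no earlier general result for non-acyclic Koszul complexes.

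We answer both questions without assuming acyclicity. Write $\|\xi\|_U$ for the sum of the absolute values of the eigenvalues of $\xi$ on a representation $U$. For a compact connected group $K$ acting on a symplectic manifold $M$ we assume only that

$$\|\xi\|_{T_xM}\ \ge\ 2\,\|\xi\|_{\mathfrak k}\qquad\text{for all }x\in J^{-1}(0),\ \xi\in\mathfrak k_x. \tag{1.1}$$

Then, for Fedosov's star product, the quantum Koszul homology is a flat deformation of the classical one in every degree (Theorem 4.4). The factor $2$ cannot be lowered.

For cotangent bundles (1.1) is the exact condition, and it has a geometric meaning. The canonical homogeneous star product on $T^*Q$ commutes with reduction if the principal isotropy algebra of $Q$ is abelian. Otherwise no star product does (Theorem 4.7).

Both results rest on an algebraic theorem for representations of complex reductive groups (Theorem 3.3). To prove it we compactify the group and identify the order filtration of the quantum Koszul complex with a Hodge filtration. Inequality (1.1) is what prevents the boundary from contributing.

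The idea of applying Saito's theory to the commuting variety is due to Ginzburg [Gin]. Our boundary estimate is a weight argument of the kind used by Teleman [Tel], and related vanishing theorems on group compactifications are due to Brion [Bri]. The weight function in (1.1) is the monopole dimension of [GW, Nak], and it also occurs in the work of Benoist and Kobayashi [BK].

Two limitations should be stated. Outside cotangent bundles we do not claim that (1.1) is necessary. Moreover, the algebra we quantize is the Śniatycki–Weinstein reduction $(C^\infty(M)/(J))^K$ of [SW]. It is the function algebra of $J^{-1}(0)/K$ whenever $(J)$ is the full vanishing ideal.

**Organization of the paper.** Section 2 collects definitions and the results we quote. The algebraic theorem is proved in Section 3. In Section 4 we pass to Hamiltonian manifolds and then to cotangent bundles. Section 5 treats the commutator equations.

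## 2 Preliminaries

### 2.1 Star Products and Koszul Complexes

Functions are complex-valued. We absorb $\mathrm i$ into $\hbar$, so that $[f,g]_\star=\hbar\{f,g\}+O(\hbar^2)$. Let a compact connected group $K$ act on a Poisson manifold $M$, with momentum map $J$ satisfying $\{J_\xi,J_\eta\}=J_{[\xi,\eta]}$.

A *quantum momentum map* is a linear map $\hat J=J+O(\hbar)$ with $[\hat J_\xi,\hat J_\eta]_\star=\hbar\hat J_{[\xi,\eta]}$. The pair $(\star,\hat J)$ is *equivariant* if $\star$ is invariant and $[\hat J_\xi,f]_\star=\hbar\{J_\xi,f\}$ for all $f$. The *quantum Koszul complex* is $C^\infty(M)[[\hbar]]\otimes\Lambda^\bullet\mathfrak k$ with differential

$$\begin{aligned}\hat\partial(f\otimes\xi_1\wedge\dots\wedge\xi_k)={}&\sum_i(-1)^{i+1}f\star\hat J_{\xi_i}\otimes\xi_1\wedge\dots\widehat{\xi_i}\dots\wedge\xi_k\\&+\hbar\sum_{i<j}(-1)^{i+j}f\otimes[\xi_i,\xi_j]\wedge\xi_1\wedge\dots\widehat{\xi_i}\dots\widehat{\xi_j}\dots\wedge\xi_k .\end{aligned}\tag{2.1}$$

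Modulo $\hbar$ this is the Koszul differential $\partial$ of $J$.

**Definition 2.1 (Commuting with reduction).** We say that $(\star,\hat J)$ *commutes with reduction* if every $\partial$-cycle *lifts*, i.e. is the term of order zero of a $\hat\partial$-cycle.

**Lemma 2.2.** *Let $(C[[\hbar]],\hat\partial)$ be a $\mathbb C[[\hbar]]$-linear deformation of a complex $(C,\partial)$.*

1. *All cycles lift if and only if $H(C[[\hbar]])\to H(C)$ is onto. In this case $H(C[[\hbar]])\cong H(C)[[\hbar]]$.*
2. *If a morphism between two such complexes is a quasi-isomorphism modulo $\hbar$, then all cycles lift in one of them if and only if they do in the other.*
3. *In the complex (2.1), a cycle lifts as soon as it lifts near every point of $J^{-1}(0)$.*

*Proof.* Boundaries always lift, which gives the first equivalence. By homological perturbation, $C[[\hbar]]$ is homotopy equivalent to $H(C)[[\hbar]]$ with a differential divisible by $\hbar$. If all classes lift, their lifts generate topologically, so this differential vanishes.

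Applying the first part to a mapping cone shows that the morphism in the second part is a quasi-isomorphism. This gives the second part.

Near a point outside $J^{-1}(0)$ every cycle is a boundary and therefore lifts. Local lifts $Z_\alpha$ patch to the lift $\sum\varphi_\alpha\star Z_\alpha$, where $(\varphi_\alpha)$ is a partition of unity, because $\hat\partial$ commutes with left multiplication. ∎

**Example 2.3.** The following pairs are equivariant, with $\hat J=J$.

1. The Weyl–Moyal product on a unitary representation, with the quadratic momentum map.
2. Fedosov's star product for an invariant symplectic connection, with no additional two-form [Fed1].
3. The standard-ordered homogeneous star product $\star_\nabla$ on $T^*Q$, for an invariant torsion-free connection $\nabla$ on $Q$ [BNW].

The product $\star_\nabla$ is defined by a symbol calculus $\mathrm{Op}$ with $\mathrm{Op}(F\star_\nabla G)=\mathrm{Op}(F)\mathrm{Op}(G)$. It sends functions on $Q$ to multiplication operators and the linear function of a vector field $X$ to $\hbar\mathscr L_X$. Changing $\nabla$ amounts to an equivalence which fixes these functions.

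### 2.2 Weights

Let $G$ be a connected complex reductive group with maximal torus $T$, and let $V$ be a finite-dimensional representation. On the real span of the cocharacters of $T$ put

$$\Delta(\lambda)=\tfrac12\big(\|\lambda\|_V-\|\lambda\|_{\mathfrak g}\big).$$

This function is linear on the cones of a finite rational fan.

**Definition 2.4 (Admissibility).** The representation $V$ is *admissible* if $\Delta\ge0$. A Hamiltonian action is *admissible* if it satisfies (1.1).

**Example 2.5.** The following representations are admissible, and none has an acyclic Koszul complex.

1. The adjoint representation of a non-trivial group, where $\Delta=0$.
2. The sum of $2k-2$ copies of the standard representation of $\mathrm{GL}_k$. Here $\Delta=(k-1)\sum|\lambda_i|-\sum_{i<j}|\lambda_i-\lambda_j|$.
3. The representation space of an extended Dynkin quiver with dimension vector $n\delta$. Let $a(u)$ count the eigenvalues of $\lambda$ larger than $u$. Then $\Delta=\frac12\int(a(u),a(u))\,du$ for the symmetrized Euler form, which is semidefinite.

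### 2.3 Compactifications and Hodge Modules

Let $G\times G$ act on $G$ by $(g_1,g_2)g=g_2gg_1^{-1}$. **Invariants and weights will always refer to the second factor.**

We use the following facts on toroidal embeddings, see [BrK, §§6.1–6.2] and [BB]. They hold for any smooth projective equivariant compactification of $G$ which dominates both the wonderful compactification of the adjoint group and the closure of the set of graphs $\{(v,gv):v\in V\}$ in the Grassmannian of $V\oplus V$. Such a compactification exists by equivariant resolution of singularities.

**Proposition 2.6.** *There is a smooth projective $G\times G$-equivariant compactification $X$ of $G$, with simple normal crossing boundary $Y$, such that:*

1. *The graphs of the elements of $G$ extend to a subbundle $E\subseteq X\times(V\oplus V)$.*
2. *The action map from $\mathfrak g\oplus\mathfrak g$ to $T_X(-\log Y)$ is a surjective bundle map.*
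3. *Every component of $Y$ is of the form $Y_\lambda$, where $\lambda$ is a cocharacter and $Y_\lambda$ is the only component containing $x_\lambda=\lim_{t\to0}\lambda(t)$. The weight of $\lambda$ on the normal line at $x_\lambda$ is positive.*
4. *Let $P$ be the parabolic subgroup whose roots satisfy $\alpha(\lambda)\le0$. Then $Y_\lambda=G\times_PZ$, where $Z$ is connected, contains $x_\lambda$, and is fixed pointwise by $\lambda(\mathbb C^\times)$.*

The next statement is Saito's strictness theorem for projective direct images. We write it using the logarithmic de Rham resolution of the filtered $\mathscr D$-module $\omega_E(*D)$, see [Sai, Theorem 2.14 and Proposition 3.11] and [MP, §3].

**Theorem 2.7 (Saito).** *Let $E$ be a smooth variety with a simple normal crossing divisor $D$, and let $p\colon E\to A$ be a projective morphism to a vector space. With $\zeta\in A^*$ put*

$$\mathcal C^k=\Omega^k_E(\log D)\otimes\mathbb C[\zeta],\qquad F_m\mathcal C^k=\Omega^k_E(\log D)\otimes\mathbb C[\zeta]_{\le m+k},$$

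*with differential $d+\langle\zeta,dp\rangle\wedge$. Then all maps $\mathbb H^i(E,F_m\mathcal C)\to\mathbb H^i(E,\mathcal C)$ are injective.*

*Moreover, the filtered spaces $\mathbb H^i(E,\mathcal C)$ are the global sections of the filtered right $\mathscr D_A$-modules underlying the cohomology objects of the mixed Hodge complex $(p|_{E\setminus D})_*\mathbb Q^H[\dim E]$.*

## 3 Reduction of Linear Actions

Let $n=\dim V$ and let $\mathscr D$ be the algebra of polynomial differential operators on $V$, filtered by order. For $\xi\in\mathfrak g$ let $\xi_V$ be the vector field $v\mapsto\xi v$. For $\chi\in(\mathfrak g^*)^G$ put

$$\tau_\chi(\xi)=-\xi_V-\tfrac12\operatorname{tr}_V(\xi)+\chi(\xi).$$

Thus $\tau_0$ is the Weyl-ordered quantization of the momentum map $\mu\colon T^*V\to\mathfrak g^*$.

Let $C(V,\chi)=\mathscr D\otimes\Lambda^\bullet\mathfrak g$, with the differential (2.1) for $\hbar=1$ and $\hat J=\tau_\chi$. We filter it by

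$$F_m(\mathscr D\otimes\Lambda^j\mathfrak g)=F_{m-j}\mathscr D\otimes\Lambda^j\mathfrak g .$$

The associated graded complex is the Koszul complex of $\mu$.

### 3.1 The Logarithmic Complex

Take $X$ and $E$ as in Proposition 2.6. Let $\pi\colon E\to X$ and $p\colon E\to V\oplus V$ be the projections, and put $D=\pi^{-1}(Y)$. The map $p$ is projective, so Theorem 2.7 applies.

The complex $\mathcal C$ is equivariant, and $G$ acts rationally on its hypercohomology. For a character $\theta$ of $G$, a superscript $\theta$ denotes the subspace on which $G$ acts by $\theta$. Taking this subspace is an exact functor.

We first compute on the affine open set $E\setminus D=G\times V$.

**Lemma 3.1.** *Up to shifts of degree and filtration, $\Gamma(G\times V,\mathcal C)^\theta$ is filtered quasi-isomorphic to $C(V,\theta+\frac12\operatorname{tr}_V)$.*

*Proof.* Here $p(g,v)=(v,gv)$. Write $\zeta=(\zeta_1,\zeta_2)$ and put $\eta=g^{-1}\zeta_2$. Then $v,\zeta_1,\eta$ are invariant and $\langle\zeta,p\rangle=\langle\zeta_1+\eta,v\rangle$. Viewing $\mathfrak g^*$ as left-invariant one-forms, the $\theta$-part is

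$$\theta(g)^{-1}\cdot\Lambda^\bullet\mathfrak g^*\otimes\Omega^\bullet(V)[\zeta_1,\eta].$$

Now differentiate at fixed $\zeta_2$. We obtain the Chevalley–Eilenberg cochains of $\mathfrak g$ with values in the complex

$$\big(\Omega^\bullet(V)[\zeta_1,\eta],\ d+\langle\zeta_1+\eta,dv\rangle\wedge\big),$$

on which $\mathfrak g$ acts by

$$\xi\cdot\phi=\langle\eta,\xi v\rangle\phi+\sum_{i,j}\eta_i\xi_{ij}\frac{\partial\phi}{\partial\eta_j}-\theta(\xi)\phi. \tag{3.1}$$

The subcomplex $\mathbb C[v,\eta]\,dv_1\wedge\dots\wedge dv_n$ is $\mathfrak g$-stable. Its inclusion is a filtered quasi-isomorphism, since the graded differential is the Koszul differential of the regular sequence $\zeta_1+\eta$.

Identify $\mathbb C[v,\eta]$ with $\mathscr D$ by $v^\alpha\eta^\beta\mapsto v^\alpha\partial^\beta$. Then (3.1) is right multiplication by $\xi_V-\theta(\xi)=-\tau_\chi(\xi)$, where $\chi=\theta+\frac12\operatorname{tr}_V$.

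Finally, $\mathfrak g$ is unimodular. Contraction with a generator of $\Lambda^{\mathrm{top}}\mathfrak g$ therefore identifies cochains with chains, and it matches the filtrations up to a shift. ∎

The next lemma is the key step. It shows that the boundary does not contribute to the $\theta$-part.

**Lemma 3.2.** *Assume that $\theta(\lambda)+\frac12\operatorname{tr}_V(\lambda)\le\Delta(\lambda)$ for all cocharacters $\lambda$. Then, for every $m$, restriction gives an isomorphism*

$$\mathbb H^\bullet(E,F_m\mathcal C)^\theta\longrightarrow H^\bullet\big(\Gamma(G\times V,F_m\mathcal C)^\theta\big).$$

*Proof.* We first reduce to vector bundles on $X$. Since $F_m\mathcal C=0$ for $m\ll0$, it suffices to treat $\operatorname{gr}_m\mathcal C$. Its differential $\langle\zeta,dp\rangle\wedge$ is $\mathcal O_E$-linear. Filter this complex by means of

$$0\to\pi^*\Omega^1_X(\log Y)\to\Omega^1_E(\log D)\to\pi^*E^*\to0 .$$

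The graded pieces are the pull-backs of the complexes

$$\Omega^a_X(\log Y)\otimes\Lambda^\bullet E^*\otimes\operatorname{Sym}^{m+a+\bullet}(V\oplus V),$$

with the Koszul differential of the inclusion $E\subseteq V\oplus V$. Put $E'=(V\oplus V)/E$. Such a complex has the single cohomology sheaf $\Omega^a_X(\log Y)\otimes\det E^*\otimes\operatorname{Sym}^{m+a+n}E'$.

As $\pi_*\mathcal O_E=\operatorname{Sym}E^*$, it remains to show that $H^\bullet(X,\mathcal F)^\theta\to H^\bullet(X\setminus Y,\mathcal F)^\theta$ is bijective for all bundles

$$\mathcal F=\Omega^a_X(\log Y)\otimes\det E^*\otimes\operatorname{Sym}^iE^*\otimes\operatorname{Sym}^jE' .$$

The right-hand cohomology is the direct limit of the groups $H^\bullet(X,\mathcal F(B))^\theta$, where $B$ runs over the effective divisors supported on $Y$. We add one component at a time. It is then enough to prove

$$H^\bullet\big(Y_\lambda,\mathcal F(B)|_{Y_\lambda}\big)^\theta=0\qquad\text{whenever }B\ge Y_\lambda. \tag{3.2}$$

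To this end we compute the weights of $\lambda$ at $x_\lambda$. Decompose $V=V_{<0}\oplus V_0\oplus V_{>0}$ under $\lambda$. Taking the limit of the graphs of $\lambda(t)$ gives

$$E_{x_\lambda}=(V_{>0}\oplus0)\ \oplus\ \operatorname{diag}(V_0)\ \oplus\ (0\oplus V_{<0}).$$

Recall that $\lambda$ acts only on the second copy of $V$. Hence $E^*$ and $E'$ have non-negative weights, and $\det E^*$ has weight $\frac12\|\lambda\|_V-\frac12\operatorname{tr}_V(\lambda)$.

Over $g\in G$, the kernel of $\mathfrak g\oplus\mathfrak g\to T_X(-\log Y)$ is the graph of $\operatorname{Ad}_g$. So $T_X(-\log Y)$ is the bundle $E'$ for the adjoint representation. Its non-zero weights at $x_\lambda$ are the positive numbers $\alpha(\lambda)$. Therefore all weights of $\Omega^a_X(\log Y)$ are at least $-\frac12\|\lambda\|_{\mathfrak g}$.

The line $\mathcal O(B)$ has positive weight by Proposition 2.6(3). Altogether, every weight of $\mathcal F(B)\otimes\theta^{-1}$ at $x_\lambda$ is strictly larger than

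$$\Delta(\lambda)-\tfrac12\operatorname{tr}_V(\lambda)-\theta(\lambda)\ \ge\ 0 .$$

Since $\lambda$ fixes the connected variety $Z$, the weights are the same at all points of $Z$. Thus the $P$-module $U=H^\bullet(Z,\mathcal F(B)|_Z)\otimes\theta^{-1}$ has only positive weights.

By Frobenius reciprocity, the space in (3.2) is the abutment of a spectral sequence starting from the rational cohomology $H^\bullet(P,U)$. This cohomology is computed by the Levi invariants of $\Lambda^\bullet\mathfrak u^*\otimes U$, where $\mathfrak u$ is the Lie algebra of the unipotent radical of $P$. The weights of $\mathfrak u^*$ are positive too, so there are no such invariants. This proves (3.2). ∎

### 3.2 Degeneration

**Theorem 3.3 (Linear reduction).** *Let $V$ be admissible. Let $\chi\in(\mathfrak g^*)^G$ vanish on every $\lambda$ with $\Delta(\lambda)=0$, for instance $\chi=0$. Then every homogeneous Koszul cycle of $\mu$ is the symbol of a cycle of $C(V,\chi)$, and*

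$$\operatorname{gr}H_j\big(C(V,\chi)\big)\cong H_j\big(\mathbb C[T^*V]\otimes\Lambda^\bullet\mathfrak g,\partial\big)\qquad\text{for all }j .$$

*In particular, $\operatorname{gr}\big(\mathscr D/\mathscr D\tau_\chi(\mathfrak g)\big)$ is the coordinate ring of the scheme $\mu^{-1}(0)$.*

*Proof.* First let $\chi$ be rational with $\chi\le\Delta$. Passing to a finite cover of $G$ changes neither $C(V,\chi)$ nor $\Delta$. We may therefore assume that $\theta=\chi-\frac12\operatorname{tr}_V$ is a character. By Theorem 2.7 and Lemmas 3.1 and 3.2, all maps

$$H(F_mC(V,\chi))\to H(C(V,\chi))$$

are injective.

Let $z\in F_m$ represent a Koszul cycle, so that $\hat\partial z\in F_{m-1}$. By injectivity, $\hat\partial z=\hat\partial y$ for some $y\in F_{m-1}$. Then $z-y$ is a cycle with the prescribed symbol. Hence the spectral sequence of the filtration degenerates, which is the assertion. This already covers $\chi=0$.

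For the general case we show that the set of $\chi$ for which all cycles lift is Zariski closed. Under the Euler vector field of $V$, the complex $F_mC(V,\chi)$ splits into finite-dimensional subcomplexes. On each of them $\operatorname{rank}\hat\partial\ge\operatorname{rank}\partial$, with equality exactly when all cycles lift. As $\partial$ does not depend on $\chi$, equality is a closed condition.

The characters allowed in the statement form a subspace defined over $\mathbb Q$. If $\chi$ is a rational point of it, then $\varepsilon\chi\le\Delta$ for all small rational $\varepsilon$. Indeed, this only has to be checked on finitely many rays, and on each of them either $\Delta>0$ or both sides vanish. These points $\varepsilon\chi$ are Zariski dense in the subspace. ∎

**Example 3.4.** Some hypothesis is needed even for $j=0$. Let $\mathrm{GL}_2$ act on $\mathbb C^2$, and let $e$ be the class of $1$ in $\mathscr D/\mathscr D\tau_0(\mathfrak g)$. Then $v_2\partial_1e=0$ and $v_i\partial_ie=-\frac12e$. Hence

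$$0=v_1\partial_2v_2\partial_1e=v_1\partial_1(v_2\partial_2+1)e=-\tfrac14e ,$$

and the quantum reduction is zero.

## 4 Reduction of Hamiltonian Manifolds

### 4.1 Local Models

Let $M$ be symplectic, let $x\in J^{-1}(0)$ and put $L=K_x$. A star product induces a product on Taylor series at $x$. We compare it with the formal Weyl algebra $\mathcal W=\mathbb C[[T_xM]][[\hbar]]$. For $\xi\in\mathfrak l$, let $H_\xi\in\mathcal W$ be the quadratic Hamiltonian of the linearized action.

**Definition 4.1 (Centred star product).** An equivariant pair $(\star,\hat J)$ is *centred at $x$* if there is an isomorphism of its Taylor algebra with $\mathcal W$ which sends $\hat J_\xi$ to $H_\xi$ for all $\xi\in\mathfrak l$. We require the isomorphism to be continuous, $\mathbb C[[\hbar]]$-linear and tangent to the identity modulo $\hbar$.

The pair $(\star_\nabla,J)$ on $T^*Q$ is centred at every $x\in J^{-1}(0)$. To see this, linearize the $L$-action near the base point of $x$ and pass to the flat connection of the chart. Changing from standard to Weyl ordering alters $J_\xi$ by a multiple of the trace of $\xi$. This trace vanishes because $L$ is compact.

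We use the classification of Reichert and Waldmann [RW], which states the following. Every equivariant pair on a connected $M$ is equivalent, by an equivalence matching the quantum momentum maps, to a Fedosov product with an invariant formal two-form $\Omega$ and some quantum momentum map $\hat J'$. Two such pairs are equivalent if and only if their classes $[\omega+\Omega-\hat J']\in H^2_K(M)[[\hbar]]$ agree.

**Lemma 4.2.** *The Fedosov pair of Example 2.3 is centred at every $x\in J^{-1}(0)$. Two equivariant pairs centred at $x$ are equivalent on an invariant tubular neighbourhood of $Kx$.*

*Proof.* Consider a Fedosov pair with data $(\Omega,\hat J')$. Evaluating flat sections at $x$ gives an $L$-equivariant isomorphism of the Taylor algebra with $\mathcal W$. Under it, the constant term of the image of $f$ is $f(x)$.

The image of $\hat J'_\xi$ generates the same derivation as $H_\xi$. It therefore equals $H_\xi+\hat J'_\xi(x)$. For $\hat J'=J$ this proves the first claim.

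Suppose that this pair is centred. Comparing the two isomorphisms gives an automorphism $\varphi$ of $\mathcal W$ with $\varphi(H_\xi)=H_\xi+\hat J'_\xi(x)$. It is unipotent for the filtration in which coordinates have degree $1$ and $\hbar$ has degree $2$. Hence $\varphi=\exp(\hbar^{-1}\operatorname{ad}a)$ for some $a\in\mathcal W$.

Since $\varphi$ commutes with $\operatorname{ad}H_\xi$, the element $[H_\xi,a]=\hbar\{H_\xi,a\}$ is central. It has no constant term, so it vanishes. Thus $\varphi(H_\xi)=H_\xi$ and $\hat J'_\xi(x)=0$.

On a tubular neighbourhood we have $H^2_K\cong(\mathfrak l^*)^L$, by evaluating the momentum component at $x$. So all centred pairs have the same class there. ∎

By the Marle–Guillemin–Sternberg normal form [SL, Proposition 2.5], a neighbourhood of $Kx$ is isomorphic, as a Hamiltonian $K$-manifold, to a neighbourhood of $K/L$ in

$$N=(T^*K\times V)/\!\!/L .$$

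Here $V$ is the symplectic slice, regarded as a unitary representation of $L$. As $L$-modules, $T_xM\cong V\oplus\mathfrak k/\mathfrak l\oplus(\mathfrak k/\mathfrak l)^*$. Counting eigenvalues on the complex vector space $V$, we get

$$\|\xi\|_{T_xM}-2\|\xi\|_{\mathfrak k}=2\big(\|\xi\|_V-\|\xi\|_{\mathfrak l}\big).$$

Thus (1.1) at $x$ says that $V$ is admissible for the complexification of $L^0$.

**Lemma 4.3.** *If $V$ is admissible, then $N$ carries an equivariant pair which is centred at the base point and commutes with reduction.*

*Proof.* Equip $\tilde{\mathcal A}=C^\infty(T^*K\times V)[[\hbar]]$ with the tensor product of $\star_\nabla$, for a bi-invariant connection, and the Weyl–Moyal product. It has commuting quantum momentum maps $J^K$ and $J^L$. Here $J^L_\xi=p_\xi+J^V_\xi$, where $p_\xi$ is the linear function of the left-invariant vector field $\xi$. Since $L$ acts freely,

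$$\mathcal A=(\tilde{\mathcal A}/\tilde{\mathcal A}\star J^L)^L$$

is a star product algebra on $N$ [BHW], and $J^K$ makes it an equivariant pair.

*The pair is centred.* Choose an $L$-invariant complement $\mathfrak m$ of $\mathfrak l$ and identify $K$ near $L$ with $\exp(\mathfrak m)\times L$. Use a product connection there. The reduction of $T^*L\times V$ is $V$ with its Weyl–Moyal product.

Hence, near the base point, $\mathcal A$ is the product of the flat standard-ordered algebra on $T^*\mathfrak m$ with the Weyl–Moyal algebra on $V$. For $\xi\in\mathfrak l$, the element $J^K_\xi$ becomes $J^{\mathfrak m}_\xi+J^V_\xi$. This is centred because $\operatorname{tr}_{\mathfrak m}\xi=0$.

*Cycles lift on $K\times V$.* Let $\mathcal S=C^\infty(K\times V)[[\hbar]]$, with the Weyl–Moyal product in $V$. Consider the quantum Koszul complex $\mathcal S\otimes\Lambda^\bullet\mathfrak l$ of $J^V$.

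Weyl ordering identifies the polynomial subalgebra $\mathbb C[v,\bar v][\hbar]$ with the Rees algebra of $\mathscr D$, and it identifies $J^V$ with $\hbar\tau_0$. So every polynomial cycle $z_a$ has a lift $Z_a$ by Theorem 3.3.

Smooth germs are flat over analytic germs [Mal, Chapter VI], hence over polynomials. Every smooth cycle is therefore locally a finite sum $\sum f_az_a$, and $\sum f_a\star Z_a$ lifts it. By Lemma 2.2(3), all cycles lift globally.

*Cycles lift on $N$.* Let $\tilde C$ be the quantum Koszul complex of $\tilde{\mathcal A}$ for $\mathfrak k\oplus\mathfrak l$. There are projections

$$\tilde C\longrightarrow(\tilde{\mathcal A}/\tilde{\mathcal A}\star J^K)\otimes\Lambda^\bullet\mathfrak l,\qquad\tilde C^L\longrightarrow\mathcal A\otimes\Lambda^\bullet\mathfrak k .$$

Both $J^K$ and $J^L$ are submersions, so each of them has an acyclic Koszul complex. By Lemma 2.2(1) the two quotients are flat deformations. Moreover, both projections are quasi-isomorphisms modulo $\hbar$.

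The subalgebra $\mathcal S\subseteq\tilde{\mathcal A}$ maps bijectively onto $\tilde{\mathcal A}/\tilde{\mathcal A}\star J^K$, since it does so modulo $\hbar$. Left-invariant vector fields are $C^\infty(K)$-linear combinations of right-invariant ones, so $p_\xi\in\tilde{\mathcal A}\star J^K$. Thus the target of the first projection is the complex $\mathcal S\otimes\Lambda^\bullet\mathfrak l$ just considered.

By Lemma 2.2(2), cycles lift in $\tilde C$. By averaging they lift in $\tilde C^L$, and by Lemma 2.2(2) again they lift in $\mathcal A\otimes\Lambda^\bullet\mathfrak k$. ∎

### 4.2 Quantization Commutes with Reduction

**Theorem 4.4 (Singular reduction).** *Consider an admissible Hamiltonian action of a compact connected group on a symplectic manifold. Every equivariant pair which is centred at all points of $J^{-1}(0)$ commutes with reduction. In particular, this holds for Fedosov's star product with $\hat J=J$.*

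*Proof.* By Lemma 2.2(3) the question is local near the points of $J^{-1}(0)$. There the pair is equivalent, by Lemma 4.2, to the model of Lemma 4.3. A cycle multiplied by a cut-off function is a cycle on the whole model, so it lifts. ∎

In degree zero we obtain the singular counterpart of the representability and projectability studied in [DES].

**Corollary 4.5.** *In this situation put $\mathcal A=(C^\infty(M)[[\hbar]],\star)$.*

1. *In every degree, $H_j(\hat\partial)\cong H_j(\partial)[[\hbar]]$.*
2. *The algebra $\mathcal A_{\mathrm{red}}=(\mathcal A/\mathcal A\star\hat J)^K$ is a formal deformation quantization of the Poisson algebra $(C^\infty(M)/(J))^K$.*
3. *The $\mathcal A$–$\mathcal A_{\mathrm{red}}$-bimodule $\mathcal A/\mathcal A\star\hat J$ is a formal deformation of $C^\infty(M)/(J)$.*

*Proof.* Apply Lemma 2.2(1) to the Koszul complex and to its invariant subcomplex, in which cycles lift by averaging. The products are well defined because invariant elements commute with $\hat J$. ∎

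### 4.3 Homogeneous Star Products on Cotangent Bundles

We now interpret admissibility geometrically. For isotropy representations of complex reductive homogeneous spaces, the following criterion is due to Benoist and Kobayashi [BK].

**Proposition 4.6.** *Let $U$ be a real representation of a compact group $K$ with abelian principal isotropy algebra. Then $\|\xi\|_U\ge\|\xi\|_{\mathfrak k}$ for all $\xi\in\mathfrak k$.*

*Proof.* We may take $K$ connected, and we use induction on $\dim K$. The kernel of the $\mathfrak k$-action is an abelian ideal, hence central. Dividing by it changes neither side, so assume that $\mathfrak k$ acts faithfully.

In rank at most one, only $\mathfrak{su}(2)$ has to be considered. A non-trivial real representation has either the weights $\pm2$, or each of the weights $\pm1$ at least twice. This gives the inequality.

Now let the rank be at least two, and let $\mathfrak t$ be a Cartan subalgebra. The kernels of the non-zero weights of $U$ cut $\mathfrak t$ into pointed polyhedral cones. On each cone $\|\cdot\|_U$ is linear, while $\|\cdot\|_{\mathfrak k}$ is subadditive. It therefore suffices to treat a generator $\xi$ of an extremal ray.

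Some non-zero weight vanishes on such a $\xi$. So $\xi$ fixes a vector $u$ which is not fixed by $\mathfrak t$. Let $S$ be the slice at $u$, so that $U\cong\mathfrak k/\mathfrak k_u\oplus S$ under $K_u$. By the slice theorem, $K_u$ acts on $S$ with abelian principal isotropy algebra. Since $\dim K_u<\dim K$, induction gives

$$\|\xi\|_U-\|\xi\|_{\mathfrak k}=\|\xi\|_S-\|\xi\|_{\mathfrak k_u}\ge0 .\qquad∎$$

**Theorem 4.7 (Cotangent bundles).** *Let a compact connected group $K$ act on a connected manifold $Q$, and let $J$ be the canonical momentum map on $T^*Q$. The following are equivalent:*

1. *The principal isotropy algebra of $Q$ is abelian.*
2. *The action on $T^*Q$ is admissible.*
3. *For every invariant torsion-free connection, $(\star_\nabla,J)$ commutes with reduction.*
4. *Some star product on $T^*Q$, with some quantum momentum map, commutes with reduction.*

*Proof.* Assume (1). Let $x\in J^{-1}(0)$ lie over $q\in Q$, and let $S$ be the slice at $q$. For $\xi\in\mathfrak k_x\subseteq\mathfrak k_q$, Proposition 4.6 gives

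$$\|\xi\|_{T_x(T^*Q)}-2\|\xi\|_{\mathfrak k}=2\|\xi\|_{T_qQ}-2\|\xi\|_{\mathfrak k}=2\big(\|\xi\|_S-\|\xi\|_{\mathfrak k_q}\big)\ge0 .$$

This is (2). Since $(\star_\nabla,J)$ is centred, (2) implies (3) by Theorem 4.4. Clearly (3) implies (4).

Suppose that (1) fails, and let $q$ be a principal point. Then $\mathfrak k_q$ contains a copy of $\mathfrak{su}(2)$. Near $q$ the isotropy algebras form a smooth bundle. Choose sections $a=\sum a^ie_i$ and $b=\sum b^ie_i$ of this bundle, supported near $q$, such that $a$, $b$ and $[a,b]$ are linearly independent at $q$. Here $(e_i)$ is a basis of $\mathfrak k$, and we write $J_i=J_{e_i}$. As $\sum a^iJ_i=\sum b^iJ_i=0$, the element $z=a\wedge b$ is a Koszul cycle.

Let $(\star,\hat J)$ be arbitrary. After an equivalence, the first-order term of $\star$ is $\frac12\{\,,\}$. Write $\hat J=J+\hbar J'+\cdots$. We have $\sum_ia^i\{f,J_i\}=0$ for all $f\in C^\infty(Q)$, and likewise for $b$. Hence

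$$\hat\partial z=\hbar\big(\psi(a)\,b-\psi(b)\,a-[a,b]\big)+O(\hbar^2),\qquad\psi(a)=\sum_i\big(\tfrac12\{a^i,J_i\}+a^iJ'_i\big).$$

If $z$ had a lift, the coefficient of $\hbar$ would be a Koszul boundary and would vanish on $J^{-1}(0)$. But it does not vanish at $0\in T^*_qQ$. Thus (4) fails. ∎

**Corollary 4.8.** *Assume that the principal isotropy algebra is abelian. If a differential operator of order at most $m$ on $Q$ has the form $\sum P_i\circ(e_i)_Q$, then the $P_i$ can be chosen of order at most $m-1$.*

*Proof.* Give degree one to $\hbar$, to the fibre coordinates and to $\mathfrak k$. Then $\hat\partial$ preserves degrees. Given a homogeneous polynomial cycle, expand a lift along the zero section and keep the component of the same degree. This is a polynomial lift.

If the maximal order of the $P_i$ is at least $m$, their symbols of that order form a Koszul $1$-cycle. Subtracting its polynomial lift, evaluated at $\hbar=1$, lowers the order without changing the sum. Now iterate. ∎

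**Remark 4.9.**

1. The factor $2$ in (1.1) is optimal. Let $\mathrm{SO}(n)$ act on $Q=(\mathbb R^n)^{n-3}$. Proposition 4.6 for $n-2$ copies of $\mathbb R^n$ shows that (1.1) holds on $T^*Q$ with the factor $2(n-3)/(n-2)$. The principal isotropy algebra is $\mathfrak{so}(3)$, so no star product commutes with reduction.
2. Suppose that $Q$ is the total space of a principal bundle with compact structure group $H$ commuting with $K$. Choose $\nabla$ invariant under both groups. The $H$-invariant functions give a homogeneous star product on the dual of the Atiyah algebroid $TQ/H$. By averaging, it commutes with reduction whenever condition (1) of Theorem 4.7 holds.

## 5 The Commutator Equations

The identification with a Hodge filtration also has classical consequences. Let $V=\mathfrak g$, so that $\mu$ is the commutator $\mathfrak g\times\mathfrak g\to\mathfrak g$. Let $\mathfrak h$ be a Cartan subalgebra with Weyl group $W$, and put $s=\dim\mathfrak g+\dim\mathfrak h$. We need two known results.

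- By [LS], the algebra $(\mathscr D/\mathscr D\tau_0(\mathfrak g))^G$ is isomorphic to the simple ring $\mathscr D(\mathfrak h)^W$, and it contains $\mathbb C[\mathfrak g]^G$.
- Let $\tilde{\mathfrak g}=\{(\mathfrak b,x):x\in\mathfrak b\}$ be the Grothendieck–Springer space. The direct image of $\omega_{\tilde{\mathfrak g}}$ in $\mathfrak g\times\mathfrak h$ is a single Hodge module. By [Gin, §§1.3–1.6], its associated graded module $R$ is the coordinate ring of the normalized isospectral commuting variety. It is finite over $\mathbb C[\mathfrak g\times\mathfrak g]$, it is Cohen–Macaulay of dimension $s$, and $R^G=\mathbb C[\mathfrak h\times\mathfrak h]$.

**Theorem 5.1.** *Every non-zero Koszul homology module $H_j(\mathbb C[\mathfrak g\times\mathfrak g]\otimes\Lambda^\bullet\mathfrak g,\partial)$ of the commutator is Cohen–Macaulay of dimension $s$.*

The case $j=0$ is contained in [SY], which we do not use.

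*Proof.* Take $\theta=0$ in Section 3, and let $\mathcal K$ run over the mixed Hodge modules on $\mathfrak g\times\mathfrak g$ from Theorem 2.7. By Lemmas 3.1 and 3.2, the Koszul homology modules are the modules $(\operatorname{gr}\mathcal K)^G$. The ring $\mathbb C[T^*\mathfrak g]$ acts through the first factor, with $\zeta_1=-\eta$.

Each $\mathcal K$ is an equivariant $\mathscr D$-module. Since $G$ is connected, its action on $\mathcal K$ and on all subquotients is determined by the $\mathscr D$-module structure. Morphisms of mixed Hodge modules are strict, so $(\operatorname{gr}\,\cdot\,)^G$ is exact on these subquotients. It therefore suffices to show that, for every composition factor $\mathcal M$ of $\mathcal K$, the module $(\operatorname{gr}\mathcal M)^G$ is a direct summand of $R$, possibly zero.

Let $\Sigma$ be the variety of conjugate pairs of regular semisimple elements. Then $\mathcal K$ is supported on the closure of $\Sigma$.

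*Suppose that the support of $\mathcal M$ misses $\Sigma$.* Then the discriminant of the second variable acts locally nilpotently on $\mathcal M^G$. As a subquotient of $\mathcal K^G$, this module is finitely generated over the differential operators of the first variable. Hence a fixed power of the discriminant annihilates it. But the second variable makes $\mathcal M^G$ a module over the simple ring $\mathscr D(\mathfrak h)^W$. Thus $\mathcal M^G=0$.

*Suppose that the support meets $\Sigma$.* Over $\Sigma$, the fibres of $(g,x)\mapsto(x,\operatorname{Ad}_gx)$ are cosets of maximal tori. Their cohomology groups are of Tate type. They become constant on the $W$-covering of $\Sigma$ defined by the projective map

$$q\colon E_1=\tilde{\mathfrak g}\times_{\mathfrak h}\tilde{\mathfrak g}\longrightarrow\mathfrak g\times\mathfrak g .$$

The variety $E_1$ is smooth. By Saito's decomposition theorem, $\mathcal M$ is therefore a Tate twist of a direct summand of a cohomology object of $q_*\mathbb Q^H[\dim E_1]$.

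It remains to compute the invariants of the graded complex of Theorem 2.7 for $q$. Let $\mathcal N$ be the corresponding graded complex for $(x,t)\colon\tilde{\mathfrak g}\to\mathfrak g\times\mathfrak h$. Its differential is $(\langle\zeta,dx\rangle+\langle\sigma,dt\rangle)\wedge$, and its hypercohomology is $R$. Its terms are flat over $\mathbb C[t,\sigma]$, because $t$ is smooth.

In $\mathcal N\boxtimes\mathcal N$ impose $t=t'$ and $\sigma=-\sigma'$. Contracting the Koszul factor $\langle\sigma,dt-dt'\rangle$ leaves the graded complex for $q$, up to a shift. Its hypercohomology is thus computed by $R\otimes^{\mathbf L}_{\mathbb C[\mathfrak h\times\mathfrak h]}R$. Taking invariants in the second factor gives

$$R\otimes^{\mathbf L}_{\mathbb C[\mathfrak h\times\mathfrak h]}R^G=R .$$

By strictness, $(\operatorname{gr}\mathcal M)^G$ is a direct summand of $R$. ∎

## References

- [BB] F. Bien, M. Brion, *Automorphisms and local rigidity of regular varieties*, Compositio Math. 104 (1996).
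- [BFFLS] F. Bayen, M. Flato, C. Frønsdal, A. Lichnerowicz, D. Sternheimer, *Deformation theory and quantization*, Ann. Phys. 111 (1978).
- [BHP] M. Bordemann, H.-C. Herbig, M. Pflaum, *A homological approach to singular reduction in deformation quantization*, arXiv:math-ph/0603078.
- [BHW] M. Bordemann, H.-C. Herbig, S. Waldmann, *BRST cohomology and phase space reduction in deformation quantization*, Commun. Math. Phys. 210 (2000).
- [BK] Y. Benoist, T. Kobayashi, *Tempered homogeneous spaces III*, J. Lie Theory 31 (2021).
- [BNW] M. Bordemann, N. Neumaier, S. Waldmann, *Homogeneous Fedosov star products on cotangent bundles I*, Commun. Math. Phys. 198 (1998).
- [Bor] M. Bordemann, *(Bi)modules, morphismes et réduction des star-produits*, arXiv:math/0403334.
- [Bri] M. Brion, *Vanishing theorems for Dolbeault cohomology of log homogeneous varieties*, Tohoku Math. J. 61 (2009).
- [BrK] M. Brion, S. Kumar, *Frobenius Splitting Methods in Geometry and Representation Theory*, Birkhäuser, 2005.
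- [DES] M. Dippell, C. Esposito, J. Schnitzer, *Classification and reduction of homogeneous star products*, arXiv:2507.02820.
- [Fed1] B. Fedosov, *Deformation Quantization and Index Theory*, Akademie Verlag, 1996.
- [Fed2] B. Fedosov, *Non-abelian reduction in deformation quantization*, Lett. Math. Phys. 43 (1998).
- [Gin] V. Ginzburg, *Isospectral commuting variety, the Harish-Chandra D-module, and principal nilpotent pairs*, Duke Math. J. 161 (2012).
- [GW] D. Gaiotto, E. Witten, *S-duality of boundary conditions in N=4 super Yang–Mills theory*, Adv. Theor. Math. Phys. 13 (2009).
- [HS] H.-C. Herbig, G. Schwarz, *The Koszul complex of a moment map*, J. Symplectic Geom. 11 (2013).
- [Kuw] T. Kuwabara, *BRST cohomologies for symplectic reflection algebras and quantizations of hypertoric varieties*, arXiv:1311.1787.
- [LS] T. Levasseur, J. T. Stafford, *Invariant differential operators and an homomorphism of Harish-Chandra*, J. Amer. Math. Soc. 8 (1995); *The kernel of an homomorphism of Harish-Chandra*, Ann. Sci. École Norm. Sup. 29 (1996).
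- [Mal] B. Malgrange, *Ideals of Differentiable Functions*, Oxford University Press, 1966.
- [MP] M. Mustață, M. Popa, *Hodge ideals*, Mem. Amer. Math. Soc. 262 (2019).
- [Nak] H. Nakajima, *Towards a mathematical definition of Coulomb branches of 3-dimensional N=4 gauge theories, I*, arXiv:1503.03676.
- [RW] T. Reichert, S. Waldmann, *Classification of equivariant star products on symplectic manifolds*, Lett. Math. Phys. 106 (2016).
- [Sai] M. Saito, *Mixed Hodge modules*, Publ. RIMS 26 (1990).
- [SL] R. Sjamaar, E. Lerman, *Stratified symplectic spaces and reduction*, Ann. of Math. 134 (1991).
- [SW] J. Śniatycki, A. Weinstein, *Reduction and quantization for singular momentum mappings*, Lett. Math. Phys. 7 (1983).
- [SY] J. Sempliner, X. Yang, *On the normality of the commuting scheme*, arXiv:2609.27360.
- [Tel] C. Teleman, *The quantization conjecture revisited*, Ann. of Math. 152 (2000).
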